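\documentclass[11pt,a4paper]{amsart}
\usepackage{amssymb}
\usepackage[margin=1.1in]{geometry}

\newtheorem{introthm}{Theorem}
\renewcommand{\theintrothm}{\Alph{introthm}}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}

\newcommand{\CC}{\mathbb C}
\newcommand{\RR}{\mathbb R}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\cA}{\mathcal A}
\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}
\newcommand{\cK}{\mathcal K}
\newcommand{\cT}{\mathcal T}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\slf}{\mathfrak{sl}(5)}
\newcommand{\dbar}{\bar\partial}
\newcommand{\zbar}{\bar z}
\newcommand{\dd}{\mathrm d}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Der}{Der}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\wt}{wt}
\DeclareMathOperator{\gh}{gh}
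\DeclareMathOperator{\dv}{div}

\begin{document}

\title{Rigidity of minimally twisted eleven-dimensional supergravity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the minimal twist of classical eleven-dimensional supergravity, with all of its interactions, is the holomorphic-topological theory proposed by Raghavendran, Saberi, and Williams.
The equivalence is a local substitution of fields which matches the BV pairings and the BV actions. It holds in perturbation theory on the product of any Ricci-flat K\"ahler Calabi--Yau fivefold with a one-manifold.
In particular, the $L_\infty$ central extension of $E(5,10)$ that those authors found in their model is the global symmetry algebra of twisted supergravity itself.
Both results follow from a rigidity theorem: given two gradings inherited from the untwisted theory, the known free limit on flat space and the residual supersymmetry determine the interactions, the couplings to curvature, and the pairing.
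\end{abstract}
\maketitle

\setcounter{tocdepth}{1}
\tableofcontents

Costello and Li \cite{CL} twist a theory of supergravity by expanding it around a background in which the commuting ghost of local supersymmetry is a nonzero spinor $Q$.
This definition is hard to apply directly, because the interactions of supergravity are complicated.
Small interacting models of twisted supergravity have therefore usually been found indirectly and then tested against physical expectations.

Consider the eleven-dimensional theory of Cremmer, Julia, and Scherk \cite{CJS} and its \emph{minimal} twist, for which $Q$ is a Cartan pure spinor.
Saberi and Williams \cite{SW} computed the free limit of this twist on flat space.
Raghavendran, Saberi, and Williams \cite{RSW} then constructed an interacting Batalin--Vilkovisky (BV) theory with that free limit, which we will call \emph{the model}.
It lives on the product of a Calabi--Yau fivefold $(X,\Omega)$ with a one-manifold $S$, and its action is
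\begin{equation}\label{eq:action}
\begin{split}
\mathsf S_g={}&\int\Big[\beta(\dbar+\dd_S)\nu+\gamma\vee(\dbar+\dd_S)\mu+\beta\dv\mu+\frac12\frac{1}{1-\nu}\mu^2\vee\partial\gamma\Big]\wedge\Omega\\
&+\frac g6\int\gamma\,\partial\gamma\,\partial\gamma .
\end{split}
\end{equation}
Their main theorem computes the global symmetry algebra of the model on $\CC^5\times\RR$, that is, the minimal model of its $L_\infty$ algebra of fields.
The answer is a central extension of Kac's exceptional super Lie algebra $E(5,10)$ \cite{Kac}.

That theorem is a statement about the model.
Its bearing on supergravity is the subject of the two conjectures in the introduction of \cite{RSW}: that the model is the minimal twist of supergravity on flat space, and that the extension of $E(5,10)$ is a symmetry of this twist.
We prove both conjectures, and we extend the first to curved backgrounds.

\begin{introthm}\label{thm:A}
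The global symmetry algebra of the minimal twist of eleven-dimensional supergravity on $\RR^{11}$ is the non-trivial $L_\infty$ central extension of $E(5,10)$ with cocycle $\varphi(\mu,\mu',\alpha)=\alpha(\mu,\mu')|_{z=0}$.
\end{introthm}

\begin{introthm}\label{thm:B}
There is a constant $g\neq0$ with the following property.
Let $X$ be a Ricci-flat K\"ahler fivefold with a parallel holomorphic volume form of unit length, and let $S$ be an oriented Riemannian one-manifold.
Then there is a local $L_\infty$ quasi-isomorphism from the model \eqref{eq:action} to the minimal twist of supergravity on $X\times S$.
It pulls the BV pairing and the BV action of twisted supergravity back to those of the model.
\end{introthm}

The quasi-isomorphism is given by one universal formula in the fields, the curvature, and their covariant derivatives.
Since \eqref{eq:action} does not involve the metric, the twist depends up to equivalence only on $(X,\Omega)$ and the oriented manifold $S$.

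All of our statements are classical and perturbative: actions and maps are formal power series in the fields.
About supergravity we use only the theorem of \cite{SW} and three standard properties of the BV formulation. These inputs are stated in \S\ref{s:inputs}.

\subsection*{A rigidity theorem}

The twist is usually regarded as only $\ZZ/2$ graded.
Before twisting, however, there are three integer gradings: ghost number, length dimension, and the charge under a central $U(1)\subset U(5)$.
The background $Q$ breaks only one combination of them.
The other two act non-trivially on spacetime, but they are defined on jets of fields, and that suffices.

We call a theory \emph{admissible} if it carries these two gradings, has the correct free limit on flat space, and has two residual supercharges which bracket to a translation (Definition~\ref{dfn:adm}).
Our main result is that the conclusions of Theorems \ref{thm:A} and \ref{thm:B} hold for every such theory.

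\begin{introthm}\label{thm:C}
Every admissible theory is equivalent to the model \eqref{eq:action} for some $g\ne0$.
\end{introthm}

The argument runs as follows.
\begin{itemize}
\item In \S\ref{s:symmetry}, we show that the global symmetry algebra of an admissible theory is the extension of $E(5,10)$, and that translations act on it in only one way, including all higher homotopies.
\item In \S\ref{s:fields}, we recover the local $L_\infty$ algebra of fields from these data, first on flat space and then to all orders in the curvature.
\item In \S\ref{s:pairing}, we show that the BV pairing is unique up to scale.
\item In \S\ref{s:sugra}, we check that twisted supergravity is admissible.
\end{itemize}

\subsection*{Relationship to other work}

The closest result since \cite{RSW} is that of Hahner and Saberi \cite{HS}.
They describe Cederwall's pure spinor action \cite{Ced1} and its twists uniformly. This establishes the interacting \emph{maximal} twist and gives a pure spinor superfield description of the interacting minimal twist.
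To our knowledge the action \eqref{eq:action} has not been derived from that description, and its interactions are still referred to as conjectural in \cite{HPR} and as a candidate in \cite{KSSV}.
We know of no earlier computation of the minimal twist on a curved fivefold, even in the free limit.

Cederwall \cite{Ced2} first recognized the adjoint module of $E(5,10)$ in the relevant pure spinor multiplet, and $E(5,10)$ is obtained from twisted superspace in \cite{HRSW}.
Several of our tools are borrowed.
The determination of the binary bracket in Lemma~\ref{lem:brackets} is a version of the description of $E(5,10)$ as a prolongation \cite{CK}.
Absorbing the de Rham differential by a shift of the translation ghosts is standard in the local BRST cohomology of gravity \cite{BBH}.
Recovering a gauge theory from its jets at a point is the idea behind unfolded and parent formulations \cite{BG}.
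The last step of \S\ref{s:pairing} is Moser's argument \cite{Moser}.

\section{Theories on Calabi--Yau backgrounds}\label{s:setup}

In this section we introduce the class of theories to which Theorem~\ref{thm:C} applies, and we check that it contains the model.
We work over $\CC$. Signs are determined by parity alone.

\subsection{Natural BV theories}

A \emph{background} is a manifold $X\times S$ as in Theorem~\ref{thm:B}.
It has an $SU(5)$ structure, and we write all tensors in adapted frames.
We denote the eleven coframe forms by $\theta^a$, or by $\dd z_i,\dd\zbar_i,\dd t$ as on flat space. They generate an exterior algebra $\Lambda$.
Let $\cK$ be the algebra of polynomials in the components of the curvature tensor $R$ and its covariant derivatives, modulo those which vanish in every adapted frame of every background.

Let $F$ be a finite-dimensional $\ZZ/2$ graded representation of $SU(5)$. Fields are sections of the associated bundle, with components $u^A$.
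Their symmetrized covariant derivatives form a basis of $U=\CC[\partial]\otimes F^\vee$, where $\CC[\partial]$ is the polynomial ring on the eleven translations $\partial_a$. Set
\[
\cA=\prod_{n\geq0}\Sym^nU,\qquad \cA_\cK=\prod_{n\ge0}\cK\otimes\Sym^nU .
\]
We call $n$ the \emph{polynomial degree}.
The covariant derivatives $\nabla_a$ act on $\cA_\cK$ as derivations, by way of the Ricci identity.

Algebra maps and derivations are always continuous. Unless we say otherwise, they send generators to series without constant term.
We call one \emph{natural} if it is $\cK$-linear and commutes with $\slf$ and the $\nabla_a$.
It is then freely specified by equivariant values on the $u^A$.
Differential forms on the space of fields are obtained by adjoining generators $\delta u$ of opposite parity, which also count towards the polynomial degree.
A \emph{local form} is an invariant form times the volume element, modulo divergences.

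\begin{dfn}
A \emph{theory} $\cT=(F,s,\omega)$ consists of a natural odd derivation $s$ with $s^2=0$, and an $s$-invariant local two-form $\omega=\int\omega_{AB}\,\delta u^A\delta u^B\,\mathrm{vol}$ given by a constant nondegenerate odd pairing on $F$.
Its action is defined by $\iota_s\omega=\delta\mathsf S$.

A \emph{morphism} $\Phi\colon\cT\to\cT'$ is a natural algebra map $\Phi^*\colon\cA'_\cK\to\cA_\cK$ with $s\Phi^*=\Phi^*s'$.
It is an \emph{equivalence} if $\Phi^*\omega'=\omega$ and its linear part is a homotopy equivalence, with inverse and homotopies given by natural differential operators.
\end{dfn}

On each background a theory defines a local super $L_\infty$ algebra, and an equivalence is a quasi-isomorphism over every open set.
An equivalence also satisfies $\Phi^*\mathsf S'=\mathsf S$, since $\delta\Phi^*\mathsf S'=\iota_s\Phi^*\omega'=\delta\mathsf S$.
We also write $s$ for the Lie derivative along $s$.

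Setting the curvature to zero gives the \emph{flat limit} $(\cA,s)$.
It is the Chevalley--Eilenberg complex of the super $L_\infty$ algebra $L=\Pi F\otimes\CC[z,\zbar,t]$ of polynomial fields, whose brackets we denote by $\ell_n$.

\subsection{Degree and weight}\label{s:gradings}

We use two rational gradings, the \emph{degree} and the \emph{weight}:
\[
\renewcommand{\arraystretch}{1.3}
\begin{array}{c|ccccccc}
 & \dd z&\dd\zbar&\dd t&\nabla_z&\nabla_{\zbar}&\nabla_t&R\\\hline
\deg&1&\frac13&\frac23&0&\frac23&\frac13&\frac23\\
\wt&2&\frac43&\frac53&-2&-\frac43&-\frac53&-\frac{10}3
\end{array}
\]
These values are given by
\begin{equation}\label{eq:regrade}
\deg=\gh+\frac{r-w}{6},\qquad \wt=\frac{5w+r}{6}.
\end{equation}
Here $\gh$ is the ghost number, with $\gh\theta^a=1$; $w$ is twice the length dimension; and $r$ is the $U(1)$ charge, with values $2,-2,0$ on $\dd z,\dd\zbar,\dd t$.
The relations in $\cK$ are homogeneous, since one can rescale a background or multiply its volume form by a phase.

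Suppose $F$ is bigraded as well, and give $\delta u$ the bidegree of $u$.
Spaces of maps and of forms will always mean the direct sums of their homogeneous parts.
We will use three elementary facts repeatedly.

First, define the \emph{level} of a monomial to be minus the weight of its coefficient in $\cK$, and write $\cK=\bigoplus\cK_m$ accordingly.
Define its \emph{order} to be minus the total weight of its coefficient and of all derivatives in it.
Since $F$ is finite-dimensional, the order is bounded on monomials of fixed weight and polynomial degree.
So a series of fixed weight converges if the sum of the order and the polynomial degree of its terms tends to infinity.
Likewise, a natural linear operator of weight zero which raises the order is nilpotent.

Second, in each bidegree our complexes are products of finite-dimensional representations of $SU(5)$. By averaging, an invariant coboundary has an invariant primitive.

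Third, our complexes are complete for the filtration by polynomial degree. A filtered map which is a quasi-isomorphism on the associated graded is therefore a quasi-isomorphism.

\subsection{The model}\label{s:model}

The fields of the model $\cT_g$ are forms in $\dd\zbar$ and $\dd t$.
The fields $\beta$ and $\nu$ are scalar valued, while $\mu=\mu^i\partial_i$ and $\gamma=\gamma_i\dd z_i$ take values in the holomorphic tangent and cotangent bundles.
The lowest components of $\beta,\mu$ are odd, and those of $\gamma,\nu$ are even.
The pairing matches $\beta$ with $\nu$ and $\gamma$ with $\mu$ by integration against $\Omega$.
The action \eqref{eq:action} satisfies the classical master equation by \cite[\S1.3]{RSW}.
Here $\dim F=12\cdot2^6=768$, and every term in the linear part of $s$ contains a derivative.

Assign the following bidegrees, including the contributions of $\dd\zbar$ and $\dd t$:
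\[
\nu:(0,0),\qquad \mu^i:(1,2),\qquad\gamma_i:(1,3),\qquad\beta:(2,5).
\]
As $\Omega$ has bidegree $(5,10)$, the pairing has bidegree $(7,15)$ and every term of \eqref{eq:action} has bidegree $(8,15)$. Thus $s$ has bidegree $(1,0)$.

Let $E$ be the polynomial form of $E(5,10)$.
Its even part consists of the divergence-free polynomial vector fields on $V=\CC^5$, and its odd part of the closed polynomial two-forms.
Vector fields act by Lie derivative, and $[\alpha,\alpha']=\Omega^{-1}\vee(\alpha\wedge\alpha')$.
Write $E=\bigoplus_{j\geq-2}E_j$, where $E_{2k-2}$ and $E_{2k-1}$ consist of the vector fields and the two-forms whose coefficients have degree $k$.
In particular
\[
E_{-2}=V,\qquad E_{-1}=\wedge^2V^\vee,\qquad E_0=\slf .
\]
If $\varpi_p$ is the highest weight of $\wedge^pV^\vee$, then $E_{2k-2}$ and $E_{2k-1}$ are irreducible with highest weights $k\varpi_1+\varpi_4$ and $k\varpi_1+\varpi_2$.
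The $E_j$ are therefore non-trivial and pairwise non-isomorphic.
The common kernel of the holomorphic translations $\partial_i$ on $E$ is $E_{-2}\oplus E_{-1}$.

By the Poincar\'e lemma, the $\ell_1$-cohomology of the polynomial fields of the model is
\begin{equation}\label{eq:H}
H(L)\cong E\oplus\CC b
\end{equation}
as a module for $\slf$ and translations. Here $\alpha=\partial\gamma$, and $b$ is the even class $\beta=1$.
For $g=1$ the induced bracket is that of $E$, with $b$ central \cite[\S2]{RSW}.

\subsection{Admissible theories}

\begin{dfn}\label{dfn:adm}
A theory is \emph{admissible} if it satisfies the following conditions.
\begin{enumerate}
\item[(A1)] $F$ has an $SU(5)$-invariant bigrading for which $s$ has bidegree $(1,0)$ and $\omega$, including its volume element, has bidegree $(7,15)$.
\item[(A2)] The $\ZZ/2$ graded complex $(L,\ell_1)$ is connected to that of the model by a chain of quasi-isomorphisms commuting with $\slf$ and translations.\footnote{It is enough to have such a chain for smooth fields on $\RR^{11}$. Indeed, the equivariant functor $W\mapsto W\otimes\CC[y,\dd y]$, with additional differential $\dd y^a(\partial/\partial y^a-\partial_a)$, preserves quasi-isomorphisms. By the Poincar\'e lemma, $f(x)\mapsto f(x+y)$ is a quasi-isomorphism from the polynomial fields to the value of this functor on the smooth fields.}
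\item[(A3)] There are odd classes $q,q'\in H(L)$, annihilated by all $\partial_i$, such that $[q,q']$ acts on $H(L)$ as a nonzero holomorphic translation.
\end{enumerate}
\end{dfn}

The maps in (A2) need not respect the bigrading, the pairing, or any $\ell_n$ with $n\geq2$.
The model $\cT_1$ is admissible: take $q=\dd z_1\wedge\dd z_2$ and $q'=\dd z_3\wedge\dd z_4$.
The theory $\cT_0$ shows that (A3) cannot be omitted from Theorem~\ref{thm:C}.

\section{Rigidity of the global symmetry algebra}\label{s:symmetry}

Throughout this section we work in the flat limit of an admissible theory.
For $\kappa\in\CC$, let $\widehat E_\kappa$ be the super $L_\infty$ algebra $E\oplus\CC b$ with $b$ central, with the binary bracket of $E$, and with $\ell_3=\kappa\varphi\,b$.
The cocycle $\varphi$ of Theorem~\ref{thm:A} is supported on $E_{-2}\otimes E_{-2}\otimes E_{-1}$.

\begin{thm}\label{thm:min}
For any admissible theory, the minimal model of $L$ is $\widehat E_1$.
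\end{thm}

\subsection{The brackets on cohomology}

We give an element of $L$ bidegree $(1-j,-m)$ if it is dual to a generator of $\cA$ of bidegree $(j,m)$. Then $\ell_n$ has bidegree $(2-n,0)$.

Every $L_\infty$ algebra is isomorphic to the direct sum of a minimal one and an acyclic complex with no higher brackets \cite[\S4.5]{Kon}.
The isomorphism is built from a splitting of the underlying complex.
We choose this splitting, and hence the isomorphism, to be equivariant and homogeneous.

\begin{lem}\label{lem:brackets}
The minimal summand of $L$ is $\widehat E_\kappa$ with $\kappa\in\{0,1\}$.
The subspace $E_j$ has bidegree $(0,j)$, the class $b$ has bidegree $(-1,-5)$, and the translation $\partial_i$ acts on $H(L)$ by $\ad\partial_i$.
\end{lem}

\begin{proof}
By (A2) we have a module isomorphism \eqref{eq:H}. We may rescale it separately on $E_{\rm even}$, $E_{\rm odd}$, and $b$.
Both $\slf$ and the $\partial_i$ act by derivations of the induced bracket.
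Since $H(L)$ is multiplicity free, each $E_j$ is homogeneous, and so is $b$.

The classes $q,q'$ lie in $E_{-1}$.
The bracket of two elements of $E_{-1}$ is even and translation invariant. It has no component along $b$, because $\Sym^2E_{-1}$ has no invariants. So it lies in $E_{-2}$.
By (A3), the two equivariant maps $V\to\operatorname{End}H(L)$ given by $v\mapsto\ad v$ and $v\mapsto\partial_v$ have images which meet non-trivially.
By Schur's lemma they are proportional, and we rescale $E_{\rm even}$ to make them equal.
The bracket $\Sym^2E_{-1}\to E_{-2}$ is a nonzero multiple of the wedge product, and we rescale $E_{\rm odd}$ to make it standard.
It follows that $E_{-2}$ has bidegree $(0,-2)$ and $E_{-1}$ has bidegree $(0,-1)$.
For $j\geq0$ the $\partial_i$ embed $E_j$ in $V^\vee\otimes E_{j-2}$, so $E_j$ has bidegree $(0,j)$.

To locate $b$ we use a secondary operation.
Let $a$ be a cocycle representing $\dd z_1\wedge\dd z_2$, and choose $a_1,a_2$ with $\ell_1a_i=\partial_ia$.
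Then $\partial_1a_2-\partial_2a_1$ is a cocycle.
The component of its class along $b$ is independent of the choices, since $\partial_iH(L)\subset E$. It is therefore preserved by the maps in (A2).
In the model we can take $a=\frac12(z_1\dd z_2-z_2\dd z_1)$ and $(a_1,a_2)=\pm\frac12(z_2,-z_1)$, so this component is nonzero.
Making homogeneous choices in $L$ now shows that $b$ has bidegree $(-1,-5)$.

In particular $E$ is the degree zero part of $H(L)$, and is a subalgebra.
We show by induction on $i+j$ that the bracket $E_i\otimes E_j\to E_{i+j}$ is standard.
This is known if $i$ or $j$ is $-2$, and if $i=j=-1$.
The only other case with $i+j<0$ is $E_0\otimes E_{-1}\to E_{-1}$.
The adjoint representation occurs once in $\operatorname{End}(\wedge^2V^\vee)$, so this bracket is $c$ times the standard one. The Jacobi identity on $E_0\otimes E_{-1}\otimes E_{-1}$ gives $c=1$.
If $i+j\geq0$, the inductive hypothesis shows that the difference between the induced and the standard bracket takes values in the common kernel of the translations on $E_{i+j}$. This kernel is zero.

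By degree and weight, only two further operations are possible.
One is $\ell_2\colon E_0\otimes\CC b\to\CC b$, which vanishes by equivariance.
The other is $\ell_3\colon E_i\otimes E_j\otimes E_k\to\CC b$ with $i+j+k=-5$.
This forces the weights to be $-2,-2,-1$, and then $\ell_3=\kappa\varphi\,b$ by equivariance. Finally we rescale $b$.
\end{proof}

\subsection{Derivations}

Let $\cC$ be the Chevalley--Eilenberg algebra of $\widehat E_\kappa$.
It is generated by the spaces $E_j^\vee$, of bidegree $(1,-j)$, and an odd element $B$ of bidegree $(2,5)$.
We write $e^i$ for the odd generators dual to $E_{-2}$, and $\psi_{ij}$ for the even generators dual to $E_{-1}$.
We have shown that
\begin{equation}\label{eq:split}
\cA\cong\cC\mathbin{\widehat\otimes}\widehat{\Sym}\,N
\end{equation}
for an acyclic complex $N$.

Let $\Der\cC$ and $\Der\cA$ be the complexes of derivations without constant term, with differential $[s,-]$.
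Restricting to $\cC$ and setting $N$ to zero defines a map $\Der\cA\to\Der\cC$. It is a quasi-isomorphism, by the filtration by polynomial degree.

\begin{lem}\label{lem:der}
The cohomology of $\Der\cC$ is concentrated in non-negative integer degrees.
In degree zero and weight $m\neq0$, the action on $E^\vee$ embeds it in $\ad E_m$.
\end{lem}

\begin{proof}
We first record two facts about $E$.
Its cohomology is computed by $E_0$-invariant cochains.
There are no invariant one-cochains.
There are no invariant two-cochains either, since $E_j^\vee\cong E_k$ only for $j=k=0$ and the Killing form is not alternating.
Thus $H^1(E)=H^2(E)=0$.
Next, every derivation of $E$ of weight $m\neq0$ lies in $\ad E_m$.
Indeed, by Whitehead's lemma we can subtract an element of $\ad E_m$ so that it vanishes on $E_0$. It then commutes with $\slf$, and is zero by Schur's lemma.

All degrees in $\cC$ are integers, and a derivation of negative degree annihilates $E^\vee$.
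So a cocycle of degree zero induces a derivation of $E$, and a coboundary induces zero.
Now let $D$ be a cocycle which either has negative degree, or has degree zero and nonzero weight and annihilates $E^\vee$.
Then $DB$ has degree at most two and does not involve $B$, and $s(DB)=\pm D(sB)=0$.
By the first fact, $DB=sc$ for some $c\in E^\vee$.
Hence $D=[s,c\,\partial/\partial B]$.
\end{proof}

\subsection{The action of translations}

The translations act on $\cA$, and we encode this action in the differential $s+\dd$ on $\Lambda\otimes\cA$, where $\dd=\theta^a\partial_a$.
We compare it with a differential defined in terms of $\widehat E_\kappa$ alone.

Using \eqref{eq:split}, let $\sigma$ be the affine $\Lambda$-linear automorphism which sends $e^i$ to $e^i\pm\dd z_i$ and fixes the other generators. Set
\[
s_0=\sigma s\sigma^{-1}.
\]
The derivation $s_0$ has no constant term, because all brackets vanish on $E_{-2}$. It preserves $\Lambda\otimes\cC$ and agrees with $s$ on $N$.
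Its part of form degree one is $\pm\dd z_i[\partial/\partial e^i,s]$.
We fix the sign so that this acts on $E$ in the same way as $\dd$, namely by $\dd z_i\ad\partial_i$.

\begin{prop}\label{prop:normal}
There is an equivariant $\Lambda$-linear automorphism of $\Lambda\otimes\cA$ of bidegree $(0,0)$, without constant term and equal to the identity modulo $\Lambda^{>0}$, which conjugates $s+\dd$ to $s_0$.
\end{prop}

\begin{proof}
Suppose that, after conjugation, the two differentials agree in form degrees less than $k$, where $k\geq1$.
Since both square to zero, their difference in form degree $k$ is $\sum_{|I|=k}\theta^ID_I$ with each $D_I$ a cocycle in $\Der\cA$.
The bidegree of $D_I$ is $(1-\deg\theta^I,-\wt\theta^I)$.
By Lemma~\ref{lem:der}, $D_I$ is exact unless $\deg\theta^I=1$ and $\wt\theta^I\leq2$.

The monomials of degree one are of types $\dd z$, $\dd\zbar\,\dd t$, and $\dd\zbar^3$, with weights $2$, $3$, and $4$.
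This leaves only $\theta^I=\dd z_i$, at the step $k=1$.
In that case $D_I$ acts by zero on $E$ by our choice of $s_0$, so it is exact as well.

The difference is thus $[s,Y]$ for an invariant even derivation $Y$ of form degree $k$ and bidegree $(0,0)$.
Conjugation by $\exp Y$ removes it. The induction ends at $k=11$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:min}]
It remains to exclude $\kappa=0$.
The linear part of $s+\dd$ makes $\Lambda\otimes U$ the graded dual of the Koszul complex of the translations acting on $(L,\ell_1)$.
By (A2), the dimension of its cohomology can be computed in the model.
There the Koszul complex is quasi-isomorphic to the constant fields with zero differential, so the dimension is $768$.
If $\kappa=0$, then $\Lambda B$ is a direct summand with zero differential for the linear part of $s_0$.
Its dimension is $2^{11}>768$, which contradicts Proposition~\ref{prop:normal}.
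\end{proof}

From now on $\kappa=1$, so that $(\Lambda\otimes\cC,s_0)$ is the same for all admissible theories.

\section{From symmetries to fields}\label{s:fields}

The quasi-isomorphisms provided by Theorem~\ref{thm:min} single out the origin and are not local.
In this section we correct them to local maps, defined on all backgrounds.

\begin{thm}\label{thm:local}
Let $\cT$ and $\cT'$ be admissible.
There is a morphism $\Phi\colon\cT\to\cT'$ of bidegree $(0,0)$ whose linear part is a homotopy equivalence, with inverse and homotopies given by natural differential operators.
\end{thm}

\subsection{Flat space}

\begin{prop}\label{prop:flat}
There is an equivariant map of differential algebras $\Phi_0^*\colon\cA'\to\cA$ of bidegree $(0,0)$ which commutes with translations and whose linear part is a quasi-isomorphism.
\end{prop}

\begin{proof}
Write $\mathbf s=s+\dd$ and $\mathbf s'=s'+\dd$.
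Apply Proposition~\ref{prop:normal} to both theories, and compose the projection and the inclusion given by \eqref{eq:split}. We obtain a $\Lambda$-linear algebra map
\[
G\colon(\Lambda\otimes\cA',\mathbf s')\longrightarrow(\Lambda\otimes\cC,s_0)\longrightarrow(\Lambda\otimes\cA,\mathbf s).
\]
Modulo $\Lambda^{>0}$, its linear part is a quasi-isomorphism.

The Taylor components of $G$ are elements $G_n$ of $K_n=\Lambda\otimes\Hom(U',\Sym^nU)$.
The linear parts of $\mathbf s$ and $\mathbf s'$ define a differential $D$ on $K_n$.
With respect to $\dd$ alone, $K_n$ is the Koszul complex computing $\operatorname{Ext}_{\CC[\partial]}(U',\Sym^nU)$.
Since $U'$ is free and the form degree is bounded, the inclusion
\begin{equation}\label{eq:koszul}
K_n^{\rm loc}=\Hom_{\CC[\partial]}(U',\Sym^nU)\hookrightarrow K_n
\end{equation}
is a quasi-isomorphism.

Suppose that $G_k\in K_k^{\rm loc}$ for $k<n$.
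The equation $\mathbf sG=G\mathbf s'$ expresses $DG_n$ in terms of these $G_k$ and the nonlinear parts of $s$ and $s'$. So $DG_n\in K_n^{\rm loc}$.
By \eqref{eq:koszul}, there is an invariant odd $h\in K_n$ of bidegree $(-1,0)$ with $G_n-Dh\in K_n^{\rm loc}$.

We integrate $h$ to a homotopy.
Define algebra maps $G^\tau$, with $G^0=G$, by
\[
\partial_\tau G^\tau(u)=-(\mathbf s\,h^\tau+h^\tau\mathbf s')(u),\qquad u\in U',
\]
where $h^\tau$ is the $\Lambda$-linear derivation along $G^\tau$ which extends $h$.
In each polynomial degree the right side involves only lower Taylor components of $G^\tau$. There is therefore a unique solution, and its components are polynomial in $\tau$.
The defect $\Delta^\tau(u)=(\mathbf sG^\tau-G^\tau\mathbf s')(u)$ vanishes at $\tau=0$.
By the Leibniz rule, its $\tau$-derivative is a sum of products, each containing one value of $h$ and one value of $\Delta^\tau$ on generators.
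Induction on the polynomial degree gives $\Delta^\tau=0$.

Thus $G^1$ is again a map of differential algebras. It has the same components as $G$ below $n$, and its $n$th component is $G_n-Dh$.
For $n=1$ this changes the linear part by a null-homotopic map.
Repeating the procedure for $n=1,2,\dots$, we obtain a map all of whose components have form degree zero and commute with translations.
\end{proof}

\subsection{Curvature corrections}

Let $\cD=\prod_{n\geq1}K_n^{\rm loc}$ be the complex of derivations $\cA'\to\cA$ along $\Phi_0^*$ which commute with translations.
The obstructions to extending $\Phi_0$ lie in its cohomology.

\begin{lem}\label{lem:vanish}
The cohomology of $\cD$ vanishes in bidegree $(j,m)$ if $j\leq\frac13$ and $m\geq\frac{10}3$.
\end{lem}

\begin{proof}
By \eqref{eq:koszul}, $\cD$ is quasi-isomorphic to the complex of all $\Lambda$-linear derivations $\Lambda\otimes\cA'\to\Lambda\otimes\cA$ along $\Phi_0^*$.
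Precomposition with $\Phi_0^*$ is a quasi-isomorphism to this complex from $(\Lambda\otimes\Der\cA,[s+\dd,-])$, as one sees by filtering by polynomial degree and form degree.
By Proposition~\ref{prop:normal}, we may therefore compute with $(\Lambda\otimes\Der\cC,[s_0,-])$.

Filter by form degree. The first page is $\Lambda\otimes H(\Der\cC)$.
By Lemma~\ref{lem:der}, in the stated range it is spanned by $1\otimes H^0$ and the $\dd\zbar_k\otimes H^0$.
The factor in $H^0$ has weight at least two, and is determined by an inner derivation $\ad x$ with $x\in E_{\geq2}$.
On these inner derivations the next differential is $\ad x\mapsto\pm\sum_i\dd z_i\ad(\partial_ix)$.
It is injective, since $E$ has no center and no translation-invariant elements of non-negative weight.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:local}]
Lift $\Phi_0^*$ to a natural algebra map $\Phi^*$ by reading the partial derivatives in $\Phi_0^*(u'^A)$ as symmetrized covariant derivatives.
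The defect $\Delta=s\Phi^*-\Phi^*s'$ is a natural derivation along $\Phi^*$, and it satisfies $s\Delta+\Delta s'=0$.

Suppose that all terms of $\Delta$ have level at least $m>0$.
Modulo terms of higher level, $\nabla_a$ acts as $\partial_a$.
The part of $\Delta$ of level $m$ is therefore a cocycle of bidegree $(1,0)$ in $(\cK_m\otimes\cD)^{\slf}$.
Every element of $\cK_m$ has degree at least $\frac23$ and weight at most $-\frac{10}3$.
So Lemma~\ref{lem:vanish} shows that this cocycle is the coboundary of some invariant $Y$.
Replacing $\Phi^*(u'^A)$ by $\Phi^*(u'^A)-Y(u'^A)$ raises the level of the defect.
These corrections converge by \S\ref{s:gradings}, and the limit is a morphism.

Now consider the cone of its linear part, with differential $D$.
In the flat limit, this is an acyclic two-periodic complex of finitely generated free $\CC[\partial]$-modules.
Its modules of cycles are projective by Hilbert's syzygy theorem, so it is contractible.
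Choose an equivariant homogeneous contraction and lift it to a natural operator $h$.
Then $[D,h]-1$ raises the order and is nilpotent.
Hence $[D,h]$ is invertible, and $h[D,h]^{-1}$ is a natural contraction of the cone.
\end{proof}

\section{The BV pairing}\label{s:pairing}

Theorem~\ref{thm:local} matches the equations of motion and the gauge symmetries.
To match the actions we must compare the pairings.
Let $\cZ_\cK$ be the complex of $\delta$-closed local two-forms of an admissible theory, with differential $s$.
Let $\cZ$ be the analogous complex in the flat limit, with no condition of $\slf$-invariance.

\begin{prop}\label{prop:pairing}
In bidegree $(7,15)$, the flat limit $H(\cZ_\cK)\to H(\cZ)^{\slf}$ is injective, and its target has dimension at most one.
\end{prop}

\subsection{Two-forms on the minimal model}

Let $\Omega^2_{cl}(\cC)$ denote the $\delta$-closed two-forms on $\cC$.
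Contraction with the Euler vector field identifies it with the one-forms modulo $\delta$-exact ones.
An element of $E_0$ defines a constant vector field whose bracket with $s$ is its action on $\cC$.
Hence $\slf$ acts trivially on the $s$-cohomology of $\Omega^2_{cl}(\cC)$, and this cohomology is computed by invariant forms.

\begin{lem}\label{lem:forms}
The cohomology of $\Omega^2_{cl}(\cC)$ vanishes in bidegrees $(1,0)$, $(2,5)$, $(3,5)$, and $(5,10)$. It has dimension at most one in bidegree $(7,15)$.
\end{lem}

\begin{proof}
A two-form has degree at least two, and in degree two its weight is at most four. This deals with the first two cases.

Consider a monomial of bidegree $(j,m)$ with $n$ factors $B$ or $\delta B$.
It has $j-2n$ other factors, each of weight at most two, and their total weight is $m-5n$.
In the three remaining bidegrees, these other factors can only be of type $ee\psi$, of type $e^5$, or a single factor from $E_0^\vee$. The last type gives no invariants.
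Put
\[
\eta=\psi_{ij}e^ie^j,\qquad \vartheta=\psi_{ij}e^i\delta e^j,\qquad P=e^1\cdots e^5 .
\]
The invariant one-forms of types $ee\psi$ and $e^5$ are spanned by $\delta\eta$, $\vartheta$, and $\delta P$.
Since $B^2=0$, the invariant closed two-forms are spanned by
\[
(3,5)\colon\ \delta\vartheta;\qquad
(5,10)\colon\ \delta B\,\delta\eta,\ \ \delta(B\vartheta);\qquad
(7,15)\colon\ \delta B\,\delta P,\ \ \delta(B\eta\,\delta B).
\]
As $sB$ is a nonzero multiple of $\eta$, the form $\delta B\,\delta\eta$ is a multiple of $s(\delta B\,\delta B)$.
It remains to show that $\delta\vartheta$, $\delta(B\vartheta)$, and $\delta B\,\delta P$ are not $s$-closed.

For this we may restrict to the subalgebra $E_{<0}\oplus\CC b$.
There $s\psi=0$, and $se^i=\rho^i$ is a nonzero multiple of $\epsilon^{ijklm}\psi_{jk}\psi_{lm}$.
The identity $\psi_{ij}\rho^j=0$ and its $\delta$-derivative give
\[
s\vartheta=\pm\,\delta\psi_{ij}\,e^i\rho^j .
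\]
The part of $s\delta\vartheta$ containing $\delta e$ is thus $\pm\delta\psi_{ij}\,\delta e^i\rho^j\neq0$.
The part of $s\delta(B\vartheta)$ containing $\delta B$ is $\pm\delta B\,s\vartheta\neq0$.
The part of $s(\delta B\,\delta P)$ containing $\delta B$ is $\pm\delta B\,\delta(sP)$.
This is nonzero because $sP=\rho^i\,\partial P/\partial e^i\neq0$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:pairing}]
The closed two-forms of polynomial degree $n$ are the image of an idempotent of $\CC[S_n]$ acting on $U^{\otimes n}$, and the same idempotent cuts out the closed local two-forms.
By integration by parts, a local $n$-linear functional has a unique representative with no derivatives on its first argument.
Passing to this representative respects the filtration by level, and agrees with the flat procedure on the associated graded.
The graded piece of $\cZ_\cK$ of level $m$ is therefore $(\cK_m\otimes\cZ)^{\slf}$.

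Since $U^{\otimes n}$ is a free $\CC[\partial]$-module, the complex $(\Lambda\otimes\Omega^2_{cl}(\cA),\dd)$ resolves $\cZ$.
Applying Proposition~\ref{prop:normal}, discarding $N$, and conjugating by $\sigma$, we find
\[
H(\cZ)\cong H\big(\Lambda\otimes\Omega^2_{cl}(\cC),s_0\big)\cong\Lambda\otimes H\big(\Omega^2_{cl}(\cC),s\big).
\]
So the cohomology of the graded piece of level $m$ is
\begin{equation}\label{eq:E1}
(\cK_m\otimes\Lambda)^{\slf}\otimes H\big(\Omega^2_{cl}(\cC)\big).
\end{equation}

Let $m=0$, and write $k=\sum\dd z_i\dd\zbar_i$.
The invariants in $\Lambda$ are spanned by the powers of $k$, by $\Omega$ and $\bar\Omega$, and by their products with $\dd t$.
Those of integer degree are $1$, $k\,\dd t$, $k^3$, $\Omega$, and $k^4\dd t$.
Their bidegrees are $(0,0)$, $(2,5)$, $(4,10)$, $(5,10)$, and $(6,15)$.
By Lemma~\ref{lem:forms}, the part of \eqref{eq:E1} of bidegree $(7,15)$ has dimension at most one.

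Let $m>0$, and consider the grading $\chi=2\wt-5\deg$. It takes the value $-5$ in bidegree $(7,15)$.
We have $\chi\leq0$ on every generator of $\cC$.
On $\Lambda$ we have $\chi\leq5$, with equality only for $\bar\Omega$ and $\bar\Omega\,\dd t$.
On $\cK_m$ we have $\chi\leq-10$, with equality only for the components of $R$ itself.
A nonzero class would thus require an invariant linear function of $R$.
The only such function is the scalar curvature, which is zero.
So the graded pieces of positive level have no cohomology in bidegree $(7,15)$.
A cocycle with trivial flat class can therefore be removed by coboundaries one level at a time, and the process converges by \S\ref{s:gradings}.
\end{proof}

\subsection{Matching the actions}

\begin{proof}[Proof of Theorem~\ref{thm:C}]
Let $\cT'$ be admissible, and let $\Phi\colon\cT_1\to\cT'$ be given by Theorem~\ref{thm:local}.
We first check that $\omega$ and $\Phi^*\omega'$ have nonzero classes in $H(\cZ)$.
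Evaluate the quadratic part of a flat local two-form on constant fields.
This annihilates coboundaries, because $\ell_1$ vanishes on the constant fields of the model.
It does not annihilate $\omega$.
On constant fields, the linear part of $\Phi$ is a homotopy equivalence $(F,0)\to(F',\ell_1')$, and $\omega'$ is nondegenerate on the cohomology of the target. So it does not annihilate $\Phi^*\omega'$ either.

By Proposition~\ref{prop:pairing}, $\Phi^*\omega'$ is cohomologous to $c\,\omega$ for some $c\neq0$.
Put $g=c^{-2}$.
The substitution $(\beta,\gamma)\mapsto c^{-1}(\beta,\gamma)$ pulls $(c\,\omega,c\,\mathsf S_1)$ back to $(\omega,\mathsf S_g)$.
After composing with it, we have a morphism $\Phi\colon\cT_g\to\cT'$ such that
\[
\Phi^*\omega'=\omega+s\delta\lambda .
\]
Here $\lambda$ is a local one-form of bidegree $(6,15)$ and of polynomial degree at least two.

Set $\omega_\tau=\omega+\tau s\delta\lambda$. These forms are annihilated by $\delta$ and $s$.
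The map $Y\mapsto\iota_Y\omega$ is a bijection from natural derivations to local one-forms of polynomial degree at least two.
Every term in the linear part of $s$ contains a derivative. Relative to this bijection, each term of $Y\mapsto\iota_Ys\delta\lambda$ therefore raises the order or the polynomial degree.
By \S\ref{s:gradings}, a geometric series gives an odd natural derivation $Y_\tau$ of bidegree $(-1,0)$ with $\iota_{Y_\tau}\omega_\tau=\lambda$. Its Taylor components are polynomial in $\tau$.

By Cartan's formula, the Lie derivative of $\omega_\tau$ along $[s,Y_\tau]$ is $\pm s\delta\lambda$.
Choose the sign in $Z_\tau=\pm[s,Y_\tau]$ so that the Lie derivative along $Z_\tau$ is $-\partial_\tau\omega_\tau$.
The derivation $Z_\tau$ commutes with $s$, and each of its terms again raises the order or the polynomial degree.
So the iterated integrals solving $\partial_\tau\Psi_\tau^*=\Psi_\tau^*Z_\tau$, $\Psi_0^*=1$ converge.
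They define invertible morphisms $\Psi_\tau\colon\cT_g\to\cT_g$ with $\Psi_\tau^*\omega_\tau=\omega$.
The composite $\Phi\circ\Psi_1$ is the required equivalence.
\end{proof}

\section{The minimal twist of supergravity}\label{s:sugra}

In this section we verify the hypotheses of Theorem~\ref{thm:C} for the physical theory.

\begin{thm}\label{thm:adm}
The minimal twist of eleven-dimensional supergravity is admissible.
\end{thm}

\subsection{The untwisted theory}\label{s:inputs}

We use the complexified theory of \cite{CJS} in the BV formalism; see \cite{dWNP}, and \cite[\S2.2]{HPR} for a summary in the language of $L_\infty$ algebras.
The frame components of its fields and ghosts have the following ghost numbers and dimensions.
\[
\begin{array}{c|ccc|cccc|c|c}
 &\text{vielbein}&C^{(3)}&\text{gravitino}&\text{Lorentz}&\varepsilon&\xi&C^{(2)}&C^{(1)}&C^{(0)}\\\hline
\gh&0&0&0&1&1&1&1&2&3\\
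w&0&0&-1&0&1&2&2&4&6
\end{array}
\]
Here $\varepsilon$ is the supersymmetry ghost and $\xi$ is the diffeomorphism ghost.
The antifield of $u$ has ghost number $-1-\gh u$ and $w=-4-w(u)$.
Every background solves the field equations with vanishing three-form and gravitino.
We use the following standard properties of the expansion around it.

\begin{enumerate}
\item[(S1)] \emph{Covariance and scaling.} The expansion is built from covariant derivatives, the background curvature, and $\mathrm{Spin}(11)$-invariant tensors. Every term of the BV Lagrangian has $\gh=0$ and $w=-4$. Thus it is a theory in the sense of \S\ref{s:setup}, and $s$ has $(\gh,w,r)=(1,0,0)$.
\item[(S2)] \emph{Diffeomorphisms act by Lie derivative.} On flat space, a constant diffeomorphism ghost $v$ satisfies $\ell_2(v,-)=\partial_v$, and every other bracket with $v$ as an argument vanishes.
\item[(S3)] \emph{Symmetries of flat space.} Grade the polynomial fields by placing the ghosts in degree zero and the ghosts for ghosts in negative degrees. Their cohomology in degree zero is the super Poincar\'e algebra $\mathfrak p$ of Killing vectors and spinors. In negative degrees it is spanned by the constant $C^{(0)}$.
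\end{enumerate}

Let $Q$ be the parallel pure spinor of charge $r=5$. On flat space, the $Q$-exact translations are $\partial_{\zbar_i}$ and $\partial_t$.
The \emph{minimal twist} is obtained by the shift $\varepsilon\mapsto\varepsilon+Q$. Its brackets are
\[
\ell_n^Q=\sum_{k\geq0}\frac1{k!}\,\ell_{n+k}(Q,\dots,Q,-),
\]
and the sums are finite by ghost number.
In particular, $\ell_1^Q$ is the linearized BV differential deformed by the homotopy action of $Q$ on the supergravity multiplet.
Our remaining input is the computation of this complex.

\begin{thm}[Saberi--Williams \cite{SW}]\label{thm:SW}
On $\RR^{11}=\CC^5\times\RR$, the twist by $Q$ of the free eleven-dimensional supergravity multiplet is quasi-isomorphic to the linearization of \eqref{eq:action} as a $\ZZ/2$ graded complex, compatibly with translations and $SU(5)$.
\end{thm}

In \cite{SW} the multiplet is presented as a pure spinor superfield.
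For its identification with the component BV complex, together with the homotopy action of supersymmetry, see \cite{Ber} and \cite[\S3]{EH}.

\subsection{Admissibility}

\begin{proof}[Proof of Theorem~\ref{thm:adm}]
Let $\varepsilon_Q$ be the component of $\varepsilon$ along $Q$. It is $SU(5)$-invariant and has $(\gh,w,r)=(1,1,-5)$.

We first check that the shifted differential has no constant term on any background.
Such a term would come from a monomial $f\varepsilon_Q^n$ in $su^A$, with $f\in\cK$ and $n=\gh u^A+1\geq1$.
Then $w(u^A)=n+w(f)$, where $f$ is constant or $w(f)\leq-4$.
By the table, $f$ is constant, $n=2$, and $u^A$ is a component of $\xi$ or $C^{(2)}$.
But these components have $|r|\leq4$, whereas $r(\varepsilon_Q^2)=-10$.
So the twist is a theory in our sense.

Define the bigrading by \eqref{eq:regrade}.
Then $\varepsilon_Q$ has bidegree $(0,0)$, so the shifted differential still has bidegree $(1,0)$.
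Including its volume element, the pairing has $\gh=-1+11=10$, $w=-4+22=18$, and $r=0$.
Its bidegree is therefore $(7,15)$. This proves (A1).
Condition (A2) follows from Theorem~\ref{thm:SW}.

For (A3), work on flat space and grade the polynomial fields as in (S3).
Let $\mathfrak k$ be the $L_\infty$ subalgebra spanned by the elements of negative degree and the cocycles of degree zero.
It contains $Q$, and the projection $\mathfrak k\to\mathfrak p$ is a strict morphism.
After twisting we obtain a map of super Lie algebras
\[
\pi\colon H(\mathfrak k,\ell_1^Q)\longrightarrow H(\mathfrak p,[Q,-]).
\]
By (S3) and the finite filtration by degree, the $\ell_1^Q$-cohomology of the kernel of $\mathfrak k\to\mathfrak p$ is a trivial $\slf$-module.
So $\pi$ is an isomorphism on every non-trivial isotypic component.

The target contains the holomorphic translations $V$ and the residual supercharges $\wedge^2V^\vee$. The supercharges commute with $V$, and they bracket to $V$ by the wedge product \cite[\S3.4]{RSW}.
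Both representations lift uniquely along $\pi$.
These bracket relations lift as well, since neither $\Sym^2(\wedge^2V^\vee)$ nor $V\otimes\wedge^2V^\vee$ contains an invariant.
By (S2), the lift of $v\in V$ is the class of the constant diffeomorphism ghost, and $\ell_2^Q(v,-)=\partial_v$.
The images in $H(L)$ of two residual supercharges with nonzero wedge product therefore satisfy (A3).
\end{proof}

\begin{proof}[Proof of Theorems \ref{thm:A} and \ref{thm:B}]
Theorem~\ref{thm:B} is Theorem~\ref{thm:C} applied to the theory of Theorem~\ref{thm:adm}.
For polynomial fields, Theorem~\ref{thm:A} is a case of Theorem~\ref{thm:min}. The extension is non-trivial because $E$ has no invariant two-cochains.
For smooth fields, Theorem~\ref{thm:B} gives a quasi-isomorphism from the fields of the model on $\CC^5\times\RR$.
By \cite[\S2]{RSW}, their minimal model is the same extension of $E(5,10)$, with holomorphic coefficients.
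\end{proof}

\begin{thebibliography}{99}

\bibitem{BBH} G.~Barnich, F.~Brandt, and M.~Henneaux, \emph{Local BRST cohomology in Einstein--Yang--Mills theory}, Nucl. Phys. B \textbf{455} (1995), 357--408.

\bibitem{BG} G.~Barnich and M.~Grigoriev, \emph{First order parent formulation for generic gauge field theories}, JHEP \textbf{01} (2011), 122.

\bibitem{Ber} N.~Berkovits, \emph{Towards covariant quantization of the supermembrane}, JHEP \textbf{09} (2002), 051.

\bibitem{Ced1} M.~Cederwall, \emph{$D=11$ supergravity with manifest supersymmetry}, arXiv:1001.0112.

\bibitem{Ced2} M.~Cederwall, \emph{$SL(5)$ supersymmetry}, arXiv:2107.09037.

\bibitem{CK} S.-J.~Cheng and V.~G.~Kac, \emph{Structure of some $\ZZ$-graded Lie superalgebras of vector fields}, Transform. Groups \textbf{4} (1999), 219--272.

\bibitem{CL} K.~Costello and S.~Li, \emph{Twisted supergravity and its quantization}, arXiv:1606.00365.

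\bibitem{CJS} E.~Cremmer, B.~Julia, and J.~Scherk, \emph{Supergravity theory in eleven dimensions}, Phys. Lett. B \textbf{76} (1978), 409--412.

\bibitem{dWNP} B.~de~Wit, P.~van~Nieuwenhuizen, and A.~Van~Proeyen, \emph{Contribution to the covariant quantization of supergravity in eleven dimensions}, Phys. Lett. B \textbf{104} (1981), 27.

\bibitem{EH} R.~Eager and F.~Hahner, \emph{Maximally twisted eleven-dimensional supergravity}, arXiv:2106.15640.

\bibitem{HPR} F.~Hahner, N.~M.~Paquette, and S.~Raghavendran, \emph{Higher symmetries in twisted eleven-dimensional supergravity}, SIGMA \textbf{21} (2025), 100; arXiv:2506.02246.

\bibitem{HRSW} F.~Hahner, S.~Raghavendran, I.~Saberi, and B.~R.~Williams, \emph{Local superconformal algebras}, preprint (2024).

\bibitem{HS} F.~Hahner and I.~Saberi, \emph{Eleven-dimensional supergravity as a Calabi--Yau twofold}, Selecta Math. (2025); arXiv:2304.12371.

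\bibitem{Kac} V.~G.~Kac, \emph{Classification of infinite-dimensional simple linearly compact Lie superalgebras}, Adv. Math. \textbf{139} (1998), 1--55.

\bibitem{Kon} M.~Kontsevich, \emph{Deformation quantization of Poisson manifolds}, Lett. Math. Phys. \textbf{66} (2003), 157--216.

\bibitem{KSSV} J.~Kupka, I.~Saberi, C.~Strickland-Constable, and F.~Valach, \emph{Kodaira--Spencer theory for Courant algebroids}, arXiv:2602.04658.

\bibitem{Moser} J.~Moser, \emph{On the volume elements on a manifold}, Trans. Amer. Math. Soc. \textbf{120} (1965), 286--294.

\bibitem{RSW} S.~Raghavendran, I.~Saberi, and B.~R.~Williams, \emph{Twisted eleven-dimensional supergravity}, Commun. Math. Phys. (2023); arXiv:2111.03049. Section numbers refer to the arXiv version.

\bibitem{SW} I.~Saberi and B.~R.~Williams, \emph{Twisting pure spinor superfields, with applications to supergravity}, Pure Appl. Math. Q. \textbf{20} (2024), 645--701; arXiv:2106.15639.

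\end{thebibliography}

\end{document}
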